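\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\GD}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\Hh}{\mathcal H}
\newcommand{\N}{\mathcal N}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Cs}{\mathsf C}
\newcommand{\Ab}{\mathbf A}
\newcommand{\vb}{\mathbf v}
\newcommand{\eb}{\mathbf e}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1}.\ }
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\eu}{eu}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\title{From Four Partition Functions to All Gibbs Measures:\\
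Periodic Planar Ising Models with Couplings of Arbitrary Sign}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all Gibbs measures of the zero-field Ising model on any $\ZZ^2$-periodic planar graph, with periodic couplings of arbitrary sign, at any positive temperature. Consider the four partition functions of the fundamental domain with periodic or antiperiodic boundary conditions. If one of them exceeds the sum of the other three, there are exactly two extremal Gibbs measures. Otherwise, including in the critical case of equality, the Gibbs measure is unique. No invariance is assumed on the measures. This extends both the Aizenman--Higuchi theorem and the equation for the critical temperature of periodic ferromagnets to frustrated models, for which the usual correlation inequalities fail. The proof goes through Fisher's correspondence. We read the surface tension off the dimer characteristic polynomial, and deduce the classification from a Liouville theorem for the Kasteleyn matrix.
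\end{abstract}

\section{Introduction}

Fisher's correspondence \cite{Fisher} turns the Ising model on a planar graph $G$ into a dimer model on a decorated graph $\GD$. In the periodic setting, the free energy is then encoded by the \emph{dimer characteristic polynomial} $P$, which is computed on the fundamental domain $G_1=G/\ZZ^2$. For the critical model on isoradial graphs, Boutillier and de Tili\`ere identified $P$ with the characteristic polynomial of a Laplacian \cite{BdT}, and de Tili\`ere explained this identity by a construction on cycle rooted spanning forests \cite{dT}. A massive version is given in \cite{BdTR}. For general periodic ferromagnets, Li \cite{Li12} and Cimasoni and Duminil-Copin \cite{CDC} showed that $P$ determines the critical temperature.

All these results concern positive couplings. When both signs occur, the model is in general \emph{frustrated}: the spectral curve $\{P=0\}$ need not be a Harnack curve, and the Griffiths and FKG inequalities fail. De Tili\`ere and Rey recently classified the isoradial frustrated models of genus one \cite{dTR}. They point out that no analogue of \cite{Li12,CDC} is known for general couplings, and their fifth open question asks how the free energy is related to the other signatures of a phase transition, starting with the number of Gibbs measures.

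Even for ferromagnets, finding all Gibbs measures requires more than the free energy, because interface states have to be excluded. For the square lattice this is the theorem of Aizenman \cite{Aizenman} and Higuchi \cite{Higuchi}. Its extensions to other lattices \cite{GH} and to Potts models \cite{CDIV,GM} rely on the FKG inequality, while the general result of Dobrushin and Shlosman \cite{DS} requires very low temperature and finitely many periodic ground states.

Let $G$ be a $\ZZ^2$-periodic planar graph and let $(J_e)$ be periodic real couplings, in which the inverse temperature is absorbed. Write $\sigma_e$ for the product of the spins at the ends of $e$. For each of the four characters $\alpha:\ZZ^2\to\{\pm1\}$, consider the partition function
\begin{equation}\label{eq:four}
\sum_{\sigma:\ \sigma_{\vb+n}=\alpha(n)\sigma_{\vb}}\ \exp\Bigl(\sum_{e\in E(G_1)}J_e\sigma_e\Bigr).
\end{equation}
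Our main result is the following; a fuller statement is Theorem~\ref{thm:main2} in Section~\ref{sec:statement}.

\begin{thm}\label{thm:main}
If one of the four numbers \eqref{eq:four} is strictly larger than the sum of the other three, then the Ising model on $G$ has exactly two extremal Gibbs measures. They are exchanged by the spin flip and invariant under $2\ZZ^2$. In all other cases the Gibbs measure is unique.
\end{thm}

Some remarks are in order.
\begin{itemize}
\item On the triangular lattice with couplings $J_1,J_2,J_3$, the four numbers are proportional to $e^{J_1+J_2+J_3}$, $e^{J_1-J_2-J_3}$, $e^{-J_1+J_2-J_3}$ and $e^{-J_1-J_2+J_3}$. Thus the isotropic antiferromagnet has a unique Gibbs measure at every positive temperature. For $J_3=0$ one recovers Onsager's critical point and the Aizenman--Higuchi theorem.
\item For couplings $\beta J$, the condition is governed by the signs of four exponential polynomials in $\beta$, none of which vanishes at $\beta=0$. There are therefore finitely many transitions, and re-entrant ones are covered.
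\item The link with Laplacians of \cite{BdT,dT,BdTR} survives in a weak form. For a massive Laplacian, the non-constant Fourier coefficients of $-\log P$ count walks, so they are non-negative. We show that in the ordered regime of every model this positivity holds up to a negligible error. It takes the place of correlation inequalities.
\item The theorem says nothing about zero temperature, external fields or random couplings.
\end{itemize}

Several tools come from earlier work. Disorder lines are due to Kadanoff and Ceva \cite{KC}, and Toeplitz determinants for spin correlations go back to \cite{MPW}. The primitive of the square of a fermion is due to Smirnov \cite{Smirnov}, and maximum principles derived from Kasteleyn signs appear for bipartite graphs in \cite{KLRR}. The loops of the product of two replicas are those studied in \cite{Wilson}. The description of the Wulff shape of a ferromagnet by the real zeros of $P$ is known in the physics literature \cite{Holzer}.

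\medskip
\noindent\textbf{Outline of the paper}
\begin{description}
\item[\rm Section \ref{sec:models}:] The Ising model, its dimer representation and the Pfaffian formulas.
\item[\rm Section \ref{sec:zeros}:] Zeros of $P$ on the unit torus. Full statement of the main result.
\item[\rm Section \ref{sec:invariant}:] Translation invariant Gibbs measures, and absence of order when no partition function dominates.
\item[\rm Section \ref{sec:tension}:] A surface tension valid for all boundary conditions, and its computation.
\item[\rm Section \ref{sec:proof}:] The Liouville theorem, and the end of the proof.
\end{description}

\section{Ising model and dimer model}\label{sec:models}

This section fixes the notation and collects the classical formulas that we use. Constants $C,c>0$ may change from line to line. Vertices and faces are identified with points of the plane in a periodic way, and $\eb_1,\eb_2$ is a basis of $\ZZ^2$.

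\subsection{Ising model}

The graph $G$ is properly embedded in the plane, and $G_1$ is finite. Deleting loops, merging parallel edges, and adding vertices and edges with zero coupling changes the Gibbs measures only by independent fair signs, and multiplies the numbers \eqref{eq:four} by a common factor. So we assume that \emph{$G$ is a simple triangulation of the plane}.

A \emph{domain} is a finite connected set $D$ of vertices with connected complement. An edge or a face belongs to $D$ if one of its vertices does. We fix increasing domains $B_\ell$ approximating the disc of radius $\ell$ within a bounded distance. The measure $\mu_D^\xi$ gives a weight proportional to $\exp\sum_{e\in D}J_e\sigma_e$ to each configuration equal to $\xi$ outside $D$, and a \emph{Gibbs measure} is one having these conditional laws.

We use the following facts \cite[Chapter 7]{Georgii}. A Gibbs measure is extremal iff it is trivial on the tail $\sigma$-algebra $\mathcal T$, and conditioning on $\mathcal T$ gives the unique extremal decomposition. An extremal measure is the limit of $\mu_{B_\ell}^\xi$ for some $\xi$. A product of two extremal measures is tail trivial.

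A function of the spins is \emph{even} if it is invariant under $\sigma\mapsto-\sigma$. Even local functions are spanned by the functions
\[
\Phi^t=\prod_{e\in E_0:\ \sigma_e=1}t_e,\qquad E_0\subset E(G)\text{ finite},\quad t\in\RR^{E_0}.
\]
We denote by $\Phi_n$ the translate of $\Phi$ by $n$, and set $\sigma_\Ab=\prod_{\vb\in\Ab}\sigma_\vb$.

For a dual path $\gamma$ between faces $x$ and $y$ of $D$, crossing only edges of $D$, the \emph{disorder correlation} is
\[
\Theta_D^\xi(x,y)=\mu_D^\xi(w_\gamma),\qquad w_\gamma=\prod_{e\in\gamma}e^{-2J_e\sigma_e}.
\]
It is the factor by which the partition function changes when the couplings along $\gamma$ are reversed. Flipping the spins between two paths shows that it does not depend on $\gamma$.

\subsection{Fisher's correspondence and Kasteleyn matrix}

The \emph{Fisher graph} $\GD$ is obtained from the cubic dual of $G$ by replacing each vertex with a triangle of \emph{short} edges of weight $1$. The \emph{long} edge crossing $e$ has weight $e^{2J_e}$. Let $x_u$ be the face of $G$ containing the vertex $u$ of $\GD$. The long edges with $\sigma_e=1$ extend uniquely to a perfect matching by adding short edges. This identifies spin configurations modulo the flip with perfect matchings of $\GD$, and preserves weights up to a constant.

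Let $K$ be a periodic \emph{Kasteleyn matrix} \cite{Kasteleyn}: it is real antisymmetric, $|K_{uv}|$ is the weight of $uv$, and the product of the $K_{uv}$ counterclockwise around each face is negative. Let $X$ be an open set made of finitely many vertices, open edges and open faces of $\GD$, with $v(X)$ vertices and Euler characteristic $\eu(X)$. Let $\partial X$ be the set of oriented edges not in $X$ with a face of $X$ on their left. Multiplying the face relations gives
\begin{equation}\label{eq:parity}
\sgn\prod_{(u,v)\in\partial X}K_{uv}=(-1)^{\eu(X)+v(X)}.
\end{equation}
Two matchings which differ by one cycle have the same sign in the Pfaffian iff the product of $K$ along this cycle is negative. By \eqref{eq:parity}, this is so when the cycle encloses an even number of vertices.

Given $D$ and $\xi$, let $\D$ consist of the triangles in the faces of $D$ and of the long edges crossing edges of $D$, after deleting the vertices covered by long edges imposed by $\xi$. Its perfect matchings are the configurations of $\mu_D^\xi$, and they all have the same sign in $\Pf K_\D$. Put $\Cs_D^\xi=K_\D^{-1}$. Expanding the Pfaffian gives
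\begin{equation}\label{eq:local}
\mu_D^\xi(\Phi^t)=\Pp_t(\Cs_D^\xi),\qquad
\Pp_t(\Cs)=\sum_{E'\subset E_0}\ \prod_{e\in E'}(t_e-1)K_{u_ev_e}\ \Pf(\Cs^{T}_{E'}).
\end{equation}
Here $u_ev_e$ is the long edge crossing $e$, and $\Cs_{E'}$ is indexed by the consecutive pairs $u_e,v_e$, $e\in E'$. If $V_t$ is the antisymmetric matrix with entries $(t_e-1)K_{u_ev_e}$, then $\Pp_t(\Cs)^2=\det(1+V_t\Cs)$. The derivatives of a Pfaffian are smaller Pfaffians, which are bounded by powers of the operator norm. Hence, if $t$ and the norms of $\Cs_{E_0},\Cs'_{E_0}$ are bounded,
\begin{equation}\label{eq:stable}
|\Pp_t(\Cs)-\Pp_t(\Cs')|\le C^{|E_0|}\max_{u,v}|(\Cs_{E_0}-\Cs'_{E_0})_{uv}|.
\end{equation}

In a perfect matching of $\D\setminus\{u,v\}$, the absent long edges differ from the domain walls of a spin configuration by a dual path from $x_u$ to $x_v$. These matchings thus inject into the configurations counted by $\Theta_D^\xi(x_u,x_v)$, with the same weights. Cramer's rule for Pfaffians gives
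\begin{equation}\label{eq:monomer}
|\Cs_D^\xi(u,v)|\le\Theta_D^\xi(x_u,x_v).
\end{equation}

\subsection{Characteristic polynomial}

For $\chi=(z,w)\in(\CC^*)^2$, let $\hat K(\chi)$ be the action of $K$ on functions with $F_{u+n}=\chi^nF_u$. The \emph{characteristic polynomial} is $P(\chi)=\det\hat K(\chi)$. It has real coefficients and satisfies $P(\chi^{-1})=P(\chi)$. We write $\chi=e^{h+ik}$ with $h,k\in\RR^2$. The \emph{amoeba} is the set of $h$ for which $P(e^{h+ik})=0$ for some $k$; the components of its complement are convex \cite{GKZ}. On the unit torus $\TT^2$, the matrix $\Hh(k)=-i\hat K(e^{ik})$ is Hermitian.

Let $\Lambda\subset\ZZ^2$ have finite index. Matchings of $\GD/\Lambda$ fall into four \emph{sectors}, indexed by the characters $\alpha:\Lambda\to\{\pm1\}$ such that $\sigma_{\vb+n}=\alpha(n)\sigma_\vb$. The weight of a sector is
\[
Z_\alpha=\frac12\sum_\sigma\ \prod_{e\in E(G/\Lambda)}e^{J_e(\sigma_e+1)},
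\]
and we set $Z=\sum_\alpha Z_\alpha$. For a character $\eps:\Lambda\to\{\pm1\}$, let $K_{\Lambda,\eps}$ be the action of $K$ on functions with $f_{u+n}=\eps(n)f_u$ for $n\in\Lambda$. Kasteleyn's formula on the torus says that, for a character $\alpha_\Lambda$ and signs which do not depend on the weights,
\begin{equation}\label{eq:torus}
\pm\Pf K_{\Lambda,\eps}=p_\Lambda(\eps):=Z-2Z_{\eps\alpha_\Lambda},
\qquad\text{and}\qquad p_\Lambda(\eps)^2=\prod_{\chi|_\Lambda=\eps}P(\chi).
\end{equation}
Indeed, the signs of the sectors are given by a quadratic form on $H_1(\RR^2/\Lambda,\ZZ/2\ZZ)$ \cite{CR}. Such a form singles out one sector, and changing $\eps$ translates that sector. In particular, for $\eps\ne\eps'$,
\begin{equation}\label{eq:sum}
p_\Lambda(\eps)+p_\Lambda(\eps')=2\sum_{\alpha\notin\{\eps\alpha_\Lambda,\,\eps'\alpha_\Lambda\}}Z_\alpha>0 .
\end{equation}
So $P\not\equiv0$, and at most one of the four numbers $p(\eps)=p_{\ZZ^2}(\eps)$ is non-positive.

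\section{Zeros of the characteristic polynomial on the unit torus}\label{sec:zeros}

We need to know that $P$ has at most one zero on $\TT^2$, which is a real node. This is the case of Fisher graphs of a conjecture stated in \cite{KSW}. The proofs in \cite{Li14,CDC} treat ferromagnets, so we give one for arbitrary signs. We then state the main result.

\subsection{Signature}

\begin{lem}\label{lem:signature}
Whenever $\Hh(k)$ is invertible, it has as many positive as negative eigenvalues. In particular $P\ge0$ on $\TT^2$.
\end{lem}

\begin{proof}
Let $M_0$ be the matching made of all long edges, and let $\mathcal V$ be a union of long edges containing one vertex of each orbit. Consider $M_0$-alternating cycles on the cylinder $\GD/\ZZ\ell\eb_1$, for $\ell$ large. The contractible ones have a negative product of $K$. Two disjoint non-contractible ones bound an annulus with an even number of vertices, so their products have the same sign by \eqref{eq:parity}. Comparing with a distant translate, all non-contractible ones have the same sign $\eta_\ell$. After multiplying $K$ by $-\eta_\ell$ across a seam, all products are negative.

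Let $\Hh_m(\theta)$ be the restriction of $-iK$ to the strip $\mathcal V+\ZZ\times\{1,\dots,m\}$, acting on functions with horizontal multiplier $e^{i\theta}$. The twisted matrix on this strip modulo $\ell\eb_1$ has a Pfaffian whose terms all have the sign of that of $M_0$. Hence $\Hh_m(\theta)$ is invertible when $e^{i\ell\theta}=-\eta_\ell$, and it stays so while the weights of the short edges decrease to $0$. Its signature is therefore zero. These $\theta$ are dense as $\ell$ varies, so the signature vanishes for all but finitely many $\theta$.

Let $s(k)$ be the signature of $\Hh(k)$. The direct sum of the $\Hh(\theta,2\pi j/m)$, $1\le j\le m$, is conjugate to a perturbation of $\Hh_m(\theta)$ of bounded rank. Letting $m\to\infty$ gives $\int s(\theta,k_2)\,dk_2=0$ for almost every $\theta$. This holds in every basis of $\ZZ^2$, so all Fourier coefficients of $s$ vanish. Finally, $s$ is locally constant where $\Hh$ is invertible.
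\end{proof}

\subsection{A maximum principle}

Let $f$ be real with $Kf=0$. The flow $K_{uv}f_uf_v$ is divergence free, so there is a function $H_f$ on the faces of $\GD$ such that
\[
H_f(\text{left of }(u,v))-H_f(\text{right of }(u,v))=K_{uv}f_uf_v .
\]
Let $S$ be the support of $f$. A \emph{plateau} is a component of the complement, in the plane, of the subgraph induced by $S$. The function $H_f$ is constant on each plateau.

\begin{lem}\label{lem:max}
Suppose $f\ne0$. Let $U$ be a plateau, and $\Lambda=\{n\in\ZZ^2:U+n=U\}$. If $U$ contains finitely many $\Lambda$-orbits of faces, then $H_f$ does not attain its maximum on $U$.
\end{lem}

\begin{proof}
Suppose that it does. Since $H_f$ jumps across each boundary edge of $U$, such an edge has $U$ on exactly one side, and
\begin{equation}\label{eq:left}
K_{uv}f_uf_v>0\quad\text{for boundary edges $(u,v)$ with $U$ on their left.}
\end{equation}
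Let $A$ be the set of vertices in $U$ with a neighbor in $S$, and call \emph{spokes} the edges from $A$ to $S$. A \emph{hole} is a bounded component of the complement of $U$. A \emph{room} is a component of $U$ deprived of $A$ and of the spokes. These objects are determined by $U$. Let $N_A,N_s,N_h,N_d,N_o$ be the numbers of $\Lambda$-orbits of vertices of $A$, spokes, holes, rooms which are bounded discs, and such rooms with an odd number of vertices.

\step{Holes have an odd number of vertices}
Multiply the Kasteleyn relations over the faces of a hole. Each interior edge contributes $-1$. The boundary edges form closed walks with $U$ on their right, so by \eqref{eq:left} they also contribute $-1$ each. Thus the numbers of edges and faces have the same parity. The hole has Euler characteristic $1$, which gives the claim.

\step{Counting sign changes}
The spokes at $u\in A$ cut out as many angles. Call the angle between $uv$ and $uv'$ a \emph{change} if $K_{uv}f_v$ and $K_{uv'}f_{v'}$ have opposite signs, that is, if $f_vK_{vu}K_{uv'}f_{v'}>0$. Since $(Kf)_u=0$, there are at least two changes at $u$. If all angles of a bounded disc room are changes, then the product of $K$ along its boundary is positive by \eqref{eq:left}, and the room has an odd number of vertices by \eqref{eq:parity}. Averaging these two statements with an invariant mean on $\Lambda$, we get
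\[
N_d-N_o\le N_s-2N_A .
\]

\step{Euler characteristic}
The union of $U$ and its holes is simply connected. Its quotient by $\Lambda$ is a disc if $\Lambda=0$, and an annulus or a torus otherwise. Images of rooms in the quotient have Euler characteristic at most $0$, except for the $N_d$ discs. Hence $\mathbf 1_{\Lambda=0}-N_h=\eu(U/\Lambda)\le N_A-N_s+N_d$, and
\begin{equation}\label{eq:tutte}
N_h+N_o\ge N_A+\mathbf 1_{\Lambda=0}.
\end{equation}

\step{Conclusion}
The holes and the odd rooms are disjoint odd sets of vertices whose outer neighbors lie in $A$. Each of them sends an edge of $M_0$ to $A$, so $N_h+N_o\le N_A$ and $\Lambda\ne0$. Then $A\ne\emptyset$, since otherwise $U$ would be a single face.

Take $u\in A$ and a large $n\in\Lambda$. Choose a finite set $\gamma$ of edges of $G$ which contains those whose long edges end at $u$ and $u+n$, and such that $x_u$, $x_u+n$ are the only faces with an odd number of sides in $\gamma$. To get one, start from a dual path and add modulo $2$, if needed, the edges at one or two vertices. The long edges outside $\gamma$ extend to a matching missing exactly $u$ and $u+n$. Repeat this finite modification of $M_0$ along a sparse subgroup of finite index in $\Lambda$. The same count now gives $N_h+N_o<N_A$, contradicting \eqref{eq:tutte}.
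\end{proof}

\subsection{The node}

On $\ker\Hh(k)$, consider the Hermitian forms
\[
Q_j(F)=\langle F,\partial_{k_j}\Hh(k)F\rangle=\sum_{u,v\in\mathcal V}\sum_{n}n_jK_{u,v+n}\re(\bar F_uF_{v+n}),\qquad j=1,2.
\]
They are twice the fluxes on the torus of the periodic flow $K_{uv}\re(\bar F_uF_v)$. So $Q(F)=(Q_1(F),Q_2(F))$ vanishes iff this flow has a periodic potential.

\begin{prop}\label{prop:node}
The polynomial $P$ has at most one zero $e^{ik_0}$ on $\TT^2$. Such a zero belongs to $\{\pm1\}^2$, the kernel of $\Hh(k_0)$ has dimension $2$, and $\det(k\cdot Q)<0$ for all real $k\ne0$.
\end{prop}

\begin{proof}
At no zero is a combination $k\cdot Q$ definite, since the signature would jump in the direction $k$, contradicting Lemma~\ref{lem:signature}.

Suppose that $\chi\in\TT^2$ is a non-real zero. By the convexity of the numerical range (Toeplitz--Hausdorff), there is $F\ne0$ in the kernel with $Q(F)=0$. For $|\lambda|=1$, the function $f=\re(\lambda F)$ is non-zero, and
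\[
2H_f=\mathsf b+\re(\lambda^2\mathsf a),
\]
where $\mathsf b$ is periodic and $\mathsf a$ is a potential of $K_{uv}F_uF_v$. As $\chi^2\ne1$, the additive constant can be chosen so that $\mathsf a(\cdot+n)=\chi^{2n}\mathsf a$. Consider the faces where the periodic function $\mathsf b+|\mathsf a|$ is maximal.
\begin{itemize}
\item If $\mathsf a$ vanishes at one of them, choose $\lambda$ generic. Then $f$ has the same periodic support as $F$, and $H_f$ is maximal at this face.
\item Otherwise, choose $\lambda$ so that $\lambda^2\mathsf a>0$ at one of them. Then $H_f$ is maximal there. If it is maximal at two faces differing by $n$, then $\chi^n=\pm1$, so $n$ preserves the support of $f$.
\end{itemize}
In both cases, a translation mapping one face of a maximal plateau to another preserves this plateau. This contradicts Lemma~\ref{lem:max}.

Let $\N$ be the space of real $2\ZZ^2$-periodic solutions. It is the direct sum of the real kernels at the four real points, each of even dimension. The fluxes on $\RR^2/2\ZZ^2$ extend $Q$ to a pair of quadratic forms on $\N$, with no common non-trivial zero by Lemma~\ref{lem:max}. In dimension at least $3$, such a pair has a definite linear combination \cite{Calabi}, which is excluded. So $\dim\N\le2$.

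Finally, suppose that $k\cdot Q$ is semi-definite, and let $k'$ be independent of $k$. Then $k'\cdot Q$ has no non-trivial zero on the kernel of $k\cdot Q$, so it is definite there. Adding a small multiple of it to $k\cdot Q$ gives a definite form, which is again excluded.
\end{proof}

Let $\Pi$ be the orthogonal projection on the kernel. Taking the Schur complement, $P(e^{i(k_0+k)})$ is a positive definite quadratic form in $k$ up to $O(|k|^3)$, and
\begin{equation}\label{eq:schur}
\Hh(k_0+k)^{-1}=(k\cdot Q)^{-1}\Pi+r(k),\qquad r=O(1),\quad\nabla r=O(|k|^{-1}).
\end{equation}
Thus $\hat K^{-1}$ is always integrable on $\TT^2$. Its Fourier coefficients define an antisymmetric inverse $K^{-1}$ with bounded entries, which decay exponentially if $P$ has no zero on $\TT^2$.

\subsection{Statement of main result}\label{sec:statement}

We speak of the \emph{disordered}, \emph{critical} or \emph{ordered regime} when $\min_\eps p(\eps)$ is positive, zero or negative. By \eqref{eq:torus}, the ordered regime is the first case of Theorem~\ref{thm:main}. By Proposition~\ref{prop:node}, $P$ vanishes on $\TT^2$ only in the critical regime. Outside it, we let $\Omega$ be the component of $0$ in the complement of the amoeba.

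A change of Kasteleyn signs replaces $P(\chi)$ by $P(\eps\chi)$, so we assume that the minimum of $p$ is attained at $\eps=1$. For every $\Lambda$, the number $p_\Lambda(\eps)$ is the product of the $p(\chi)$ over real $\chi$ with $\chi|_\Lambda=\eps$, and of one factor $P(\chi)>0$ for each conjugate pair of non-real ones. Indeed, both quantities are analytic in $J$, have the same square, and are positive at $J=0$. Therefore:
\begin{equation}\label{eq:signs}
\text{all }p_\Lambda(\eps)>0\text{ in the disordered regime};\qquad p_\Lambda(1)<0\text{ in the ordered regime}.
\end{equation}

\begin{thm}\label{thm:main2}
Let $\tau$ be the surface tension of Section~\ref{sec:moving}.
\begin{enumerate}
\item Every Gibbs measure $\mu$ satisfies $\mu(\Phi^t)=\Pp_t(K^{-1})$ for all $t$.
\item In the disordered and critical regimes, the Gibbs measure is unique and $\tau=0$.
\item In the ordered regime, there are exactly two extremal Gibbs measures. They are exchanged by the spin flip and invariant under $2\ZZ^2$. Moreover $\tau(x)=\sup_{h\in\Omega}h\cdot x$.
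\end{enumerate}
\end{thm}

Here is the idea of the proof. An extremal measure is described by an inverse of $K$, whose growth is limited by $\tau$. Its difference with $K^{-1}$ can then only involve zeros of $P$ lying above the Wulff shape. These zeros yield finitely many frequencies, so local expectations are trigonometric polynomials of the position. As they are close to their bulk value at most positions, they are constant.

\section{Translation invariant Gibbs measures}\label{sec:invariant}

We first identify the even correlations of invariant measures. We then show that their odd correlations vanish outside the ordered regime.

\subsection{Even observables}

\begin{prop}\label{prop:invariant}
If $\mu$ is a $\ZZ^2$-invariant Gibbs measure, then $\mu(\Phi^t\mid\mathcal T)=\Pp_t(K^{-1})$ almost surely.
\end{prop}

\begin{proof}
Both sides are affine in each $t_e$ and equal $1$ at $t=1$. A multi-affine function with a local maximum is constant, so it suffices to prove the inequality $\le$ for $t$ close to $1$. Fix such a $t$, write $\Phi=\Phi^t$, and let $\mathcal B$ be the tail event $\{\mu(\Phi\mid\mathcal T)>\Pp_t(K^{-1})\}$.

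Divide a square of side $N=mn$ into $m^2$ blocks of side $n$. Choose independent uniform lattice points $n_j$ in the central squares of side $n/2$ of the blocks. Let $I$ be the set of $j$ for which the translate of $\mathcal B$ by $n_j$ occurs, and set
\[
L=\log\mu\Bigl(\prod_{j\in I}\Phi_{n_j}\Bigm|\text{spins outside the square}\Bigr).
\]
Note that $I$ is measurable for this conditioning. Let $\Phi^{(r)}(\xi)=\mu_{B_r}^\xi(\Phi)$. The domains $B_{n/5}+n_j$ do not touch, so the Markov property and Jensen's inequality give
\begin{equation}\label{eq:lower}
\mathbb E L\ge m^2\,\mu\bigl(\mathbf 1_{\mathcal B}\log\Phi^{(n/5)}\bigr).
\end{equation}

On the other hand, $L$ equals $\log Z'-\log Z+O(N)$, where $Z'$ and $Z$ are the dimer partition functions on $\GD/N\ZZ^2$ with and without the factors $\Phi_{n_j}$, $j\in I$. For $s\ge0$, let $\mathsf f_s=\frac12\int_{\TT^2}\log|\det(s+\hat K)|$. We have $Z\ge|p_{N\ZZ^2}(\eps)|$, and choosing $\eps$ so as to avoid the node gives $\log Z\ge N^2\mathsf f_0-o(N^2)$.

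Let $V$ be the sum of the corresponding translates of $V_t$, and let $s>0$. By \eqref{eq:torus} and antisymmetry,
\[
Z'\le2\max_\eps\det(s+K_\eps+V)^{1/2}=2\max_\eps\bigl[\det(s+K_\eps)\det(1+VR_\eps)\bigr]^{1/2},
\]
where $K_\eps=K_{N\ZZ^2,\eps}$ and $R_\eps=(s+K_\eps)^{-1}$. On the support of $V$, the matrix $1+VR_\eps$ has blocks indexed by $I$. As $m\to\infty$, the diagonal blocks converge to $1+V_t(s+K)^{-1}$. For $t$ close to $1$ this matrix is within $1/2$ of the identity, uniformly in $s$; call its determinant $g_s^2$. Dividing by the diagonal blocks and using Hadamard's inequality,
\[
\tfrac12\log\det(1+VR_\eps)\le|I|\log g_s+o(m^2)+C\sum_{i\ne j}\|R_\eps(n_i,n_j)\|^2,
\]
where $R_\eps(n_i,n_j)$ is the block between the two translates of $E_0$. By Parseval's identity, the expectation of the last sum is at most $Cm^2n^{-2}\int\|(s+\hat K)^{-1}\|^2$ for large $m$. Comparing with \eqref{eq:lower},
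\[
\mu\bigl(\mathbf 1_{\mathcal B}\log(\Phi^{(n/5)}/g_s)\bigr)\le n^2(\mathsf f_s-\mathsf f_0)+Cn^{-2}\int_{\TT^2}\|(s+\hat K)^{-1}\|^2 .
\]
By \eqref{eq:schur}, the right side is $O((n^2s^2+n^{-2})|\log s|)$. Take $s=n^{-2}$ and let $n\to\infty$. Then $g_s\to\Pp_t(K^{-1})$ and $\Phi^{(n/5)}\to\mu(\Phi\mid\mathcal T)$, which forces $\mu(\mathcal B)=0$.
\end{proof}

\begin{cor}\label{cor:invariant}
There is a unique Gibbs measure $\mu_0$ invariant under translations and the spin flip. It equals $\frac12(\mu^++\mu^-)$, where $\mu^\pm$ are extremal, invariant under $2\ZZ^2$, exchanged by the flip, and possibly equal. For every Gibbs measure $\mu$ and every even local $\Phi$,
\begin{equation}\label{eq:density}
\lim_{N\to\infty}N^{-2}\sum_{n\in[0,N)^2}|\mu(\Phi_n)-\mu_0(\Phi)|=0 .
\end{equation}
\end{cor}

\begin{proof}
Existence follows by averaging, and uniqueness from Proposition~\ref{prop:invariant}. By the same proposition, almost every extremal component of $\mu_0$ has $\mu_0$ as its symmetrization. So there are at most two components, and translations permute them.

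The averages of translates of $\mu$ converge to $\mu_0$ on even local functions. Hence the upper limit in \eqref{eq:density} is at most $\mu_0(|\Phi^{(r)}-\mu_0(\Phi)|)$ for every $r$, and this tends to $0$ by Proposition~\ref{prop:invariant}.
\end{proof}

Since $\mu^\pm$ are tail trivial, every finite set $\Ab$ of odd cardinality satisfies
\begin{equation}\label{eq:lro}
\lim_{j\to\infty}\mu_0(\sigma_\Ab\sigma_{\Ab+2j\eb_1})=\mu^+(\sigma_\Ab)^2 .
\end{equation}
Thus $\mu^+=\mu^-$ iff all these limits vanish.

\subsection{Disordered regime}

\begin{prop}\label{prop:disordered}
In the disordered regime, $\mu^+=\mu^-$.
\end{prop}

\begin{proof}
Let $\Lambda=N\ZZ^2$. As $\log P$ is analytic on $\TT^2$, the four positive numbers $p_\Lambda(\eps)$ agree up to a factor $1+O(e^{-cN})$. So $Z_\alpha/Z\to1/4$ for each $\alpha$.

Each $Z_\alpha$ is a combination of the $p_\Lambda(\eps)$ with coefficients $\pm1/4$. Inserting $\Phi^t$ multiplies $p_\Lambda(\eps)$ by $\Pp_t(K_{\Lambda,\eps}^{-1})$, and $K_{\Lambda,\eps}^{-1}(u,v)=\sum_{n\in\Lambda}\eps(n)K^{-1}(u+n,v)$. By \eqref{eq:stable}, there is $\delta>0$ such that, in each sector, the expectation of $\sigma_\Ab\sigma_{\Ab+n}$ is within $e^{-cN}$ of its value under $\mu_0$ when $|n|\le\delta N$.

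Fix an integer $M>2/\delta$, let $N=2Mj$, and work in a sector with $\alpha(N\eb_1)=-1$. Let $Y_i$ be the average of $\sigma_{\Ab+2l\eb_1}$ over $ij\le l<(i+1)j$. By \eqref{eq:lro}, the expectations of $Y_i^2$ and $Y_iY_{i+1}$ tend to $\mu^+(\sigma_\Ab)^2$ as $j\to\infty$. So $Y_M-Y_0\to0$ in $L^2$. But $Y_M=-Y_0$, whence $\mu^+(\sigma_\Ab)=0$.
\end{proof}

\subsection{Critical regime}

\begin{prop}\label{prop:critical}
In the critical regime, $|\mu_0(\sigma_\Ab\sigma_{\Ab+j\eb_1})|\le C_\Ab\,j^{-c}$ for every odd $\Ab$. In particular $\mu^+=\mu^-$.
\end{prop}

\begin{proof}
The node is at $k_0=0$. Choose a simple path of $G$ invariant under $\eb_1$. Let $\mathsf S$ be the multiplication by $+1$ above it and $-1$ below it, and let $V=\mathsf SK\mathsf S-K$. Then $V=-2K$ on the long edges crossing the path, and $V=0$ elsewhere. Let $X$ be the set of endpoints of these edges, and $d$ their number per period.

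For $\theta\in(0,2\pi)$, the operator $K_\theta$ induced by $K$ on functions with horizontal multiplier $e^{i\theta}$ is invertible on $\ell^2$ of the cylinder. Let $\phi(\theta)$ be the restriction of $1+VK_\theta^{-1}$ to functions supported on $X$, a $d\times d$ matrix. Write $T_j(\phi)$ for its Toeplitz matrix with $j\times j$ blocks.

The function $\sigma_\Ab\sigma_{\Ab+j\eb_1}$ is the product of the $\sigma_e$ over $j$ periods of the path, up to boundedly many edges near the ends. Proposition~\ref{prop:invariant} with $t=-1$ gives
\begin{equation}\label{eq:toeplitz}
\mu_0(\sigma_\Ab\sigma_{\Ab+j\eb_1})^2=\det\bigl(T_j(\phi)\oplus1+E\bigr),
\end{equation}
where $E$ is supported on boundedly many rows and columns.

\step{Regularity of the symbol}
Entries of $K_\theta^{-1}$ are Fourier coefficients of $\hat K^{-1}$ in $k_2$. The roots $\omega,\bar\omega$ of $\det(Q_1+\omega Q_2)$ are not real, and $(k\cdot Q)^{-1}$ is a combination of $(k_2-\omega k_1)^{-1}$ and its conjugate. Integrating \eqref{eq:schur} in $k_2$, we find that the entries are bounded, with a derivative growing at most logarithmically at $\theta=0^\pm$. Moreover, the columns of their jump at $0$ lie in $\N_\CC=\ker\Hh(0)$. So $\phi\in H^1(0,2\pi)$, and $E$ has bounded trace norm by Parseval's identity.

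\step{The jump}
The matrix $\Gamma=\mathsf S\phi$ is a restriction of $K_\theta\mathsf SK_\theta^{-1}$, so it is an involution and $|\det\phi|=1$. Let $\Gamma_\pm$ be its limits at $0^\pm$. The range of $\Gamma_+-\Gamma_-$ lies in $\mathcal E=\mathsf SV\N_\CC$. This space is non-zero: otherwise all periodic solutions would vanish on $X$, and the flux $Q_2$ would be zero.

Take unit solutions $F_\theta$ on the branch $k_2=\omega\theta+O(\theta^2)$ of the spectral curve, and let $v_\theta=K\mathsf SF_\theta=\mathsf SVF_\theta$. If $F_\theta$ decays upwards, then $K_\theta^{-1}v_\theta=(\mathsf S+1)F_\theta$ and $\Gamma v_\theta=v_\theta$. If it decays downwards, then $K_\theta^{-1}v_\theta=(\mathsf S-1)F_\theta$ and $\Gamma v_\theta=-v_\theta$. The two cases occur for opposite signs of $\theta$, and on both sides the limit points of $F_\theta$ span the line $\ker(Q_1+\omega Q_2)$. The same holds for $\bar\omega$, and the two lines span $\N_\CC$.

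Hence $\Gamma_+\Gamma_-=-1$ on $\mathcal E$, while $\Gamma_+\Gamma_--1$ has its range in $\mathcal E$. It follows that $\Gamma_+\Gamma_-$, and so $\phi(0^+)\phi(0^-)^{-1}$, is an involution different from $1$.

\step{The determinant}
An involution is conjugate to a unitary matrix. So there is a constant matrix $b$ with $|\det b|=1$ such that, for $\psi=b\phi$, the function $M=\psi^*\psi$ has no jump. Then $M^{\pm1}$ belong to $H^1$ of the circle, and $\det M=1$. Put $Y=T_j(M^{-1})$. We have three estimates.
\begin{itemize}
\item By Jensen's inequality, $\log\det Y\ge\tr T_j(\log M^{-1})=0$.
\item $\tr(T_j(M)Y)=jd-\sum_m\min(|m|,j)\tr\bigl(\widehat M_m\widehat{M^{-1}}_{-m}\bigr)=jd+O(1)$.
\item The matrix $T_j(M)-T_j(\psi)^*T_j(\psi)$ is non-negative. Its trace is $\sum_m\min(|m|,j)\|\widehat\psi_m\|_{\rm HS}^2$, which is at least $c\log j-C$ because $\psi$ jumps.
\end{itemize}
Since $c\le Y\le C$, we get $\tr(T_j(\psi)^*T_j(\psi)Y)\le jd+C-c\log j$. Let $\mathsf T$ be the matrix in \eqref{eq:toeplitz}, multiplied on the left by $T_j(b)\oplus1$. The inequality $\log x\le x-1$ gives
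\[
\log|\det\mathsf T|^2\le\tr\bigl(\mathsf T^*\mathsf T\,(Y\oplus1)-1\bigr)-\log\det Y\le C_\Ab-c\log j .\qedhere
\]
\end{proof}

\section{Surface tension}\label{sec:tension}

In a frustrated model there is no preferred boundary condition, so we define the surface tension by a worst case. We then show that some boundary conditions achieve it, and use them to compute it.

\subsection{Moving a defect}\label{sec:moving}

A \emph{system} is a domain with a boundary condition, or a torus, together with signs $s_e=\pm1$. Its couplings are $s_eJ_e$ and its partition function is $Z(s)$. A \emph{defect} is a face of $G$ around which the product of the $s_e$ is $-1$. Reversing the signs along a dual path $\gamma$ gives $s^\gamma$, and switches the status of the two end faces. The \emph{cost} of $\gamma$ is $\log Z(s)-\log Z(s^\gamma)$. We use three elementary facts.
\begin{enumerate}
\item[(a)] The cost is at most $C|\gamma|$ in absolute value, and costs of successive reversals add up.
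\item[(b)] Reversing all signs at a vertex amounts to flipping its spin. So in a domain the cost only depends on the endpoints of $\gamma$, and the signs can be removed from a region without defects.
\item[(c)] The ratio $Z(s^\gamma)/Z(s)$ is an average, over boundary conditions, of the same ratio in any smaller domain containing $\gamma$.
\end{enumerate}

Fix a face $o$ at the origin. Let $T_\rho(n)$ be the largest cost of a path from $o$ to $o+n$, among systems on $B_\rho$ whose only defect is $o$. By (c), it decreases as $\rho\to\infty$ to a limit $T(n)$. By (a), $|T(n)|\le C|n|$ and $T(n+n')\le T(n)+T(n')$. The \emph{surface tension}
\[
\tau(n)=\lim_{j\to\infty}T(jn)/j\ \le\ T(n)
\]
extends to a Lipschitz, convex, positively homogeneous function on $\RR^2$. It is the support function of a compact convex set $W$, the \emph{Wulff shape}.

\begin{lem}\label{lem:transport}
The function $\tau$ is a seminorm. For every $\eta>0$ there is $C_\eta$ with the following property. If a system contains the $C_\eta$-neighborhood of a segment $[x,y]$ and has at most $r$ defects there, then the cost of a path along the segment is, in absolute value, at most
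\[
\tau(y-x)+\eta|y-x|+C_\eta(1+r).
\]
On a large enough torus, this holds with the segment and the defects lifted to the plane.
\end{lem}

\begin{proof}
Choose $\rho$ and finitely many $n_i$ with $\eta$-dense directions such that $T_\rho(n_i)\le\tau(n_i)+\eta|n_i|$. Follow the segment within a bounded distance by steps $n_i$ in the two directions nearest to it, reversing the signs step by step. All but $C_\eta(1+r)$ steps move a defect which is alone in a translate of $B_\rho$, and cost at most $T_\rho(n_i)$ by (c). The other steps have a bounded cost. As $\tau$ is Lipschitz, this gives the upper bound after rescaling $\eta$.

Running the steps from $y$ to $x$ gives $\tau(n)\le\tau(-n)$, so $\tau$ is symmetric. Exchanging $s$ and $s^\gamma$ gives the lower bound.
\end{proof}

\subsection{Boundary conditions achieving the surface tension}

Recall that $W$ is the closed convex hull of its exposed points, and that these are the gradients of $\tau$ at its points of differentiability.

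\begin{lem}\label{lem:good}
Let $h_0$ be an exposed point of $W$. There are boundary conditions $\xi_\ell$ such that, uniformly over the faces $x,y$ of $B_\ell$,
\[
\Theta_{B_\ell}^{\xi_\ell}(x,y)\le\exp\bigl(-|h_0\cdot(y-x)|+o(\ell)\bigr).
\]
\end{lem}

\begin{proof}
Otherwise there are $\eta>0$ and arbitrarily large $\ell$ such that, for every $\xi$,
\[
\sum_{x,y}e^{|h_0\cdot(y-x)|}\,\Theta^\xi_{B_\ell}(x,y)\ge e^{\eta\ell}.
\]
Write $h_0=\nabla\tau(x_0)$ with $|x_0|=1$, and let $n$ be a lattice point nearest to $M\ell x_0$. We fix $M$ so large that $\tau(n+y)\le h_0\cdot(n+y)+\eta\ell/8$ whenever $|y|\le2\ell$.

Consider a system on a very large $B_\rho$ whose only defect is $o$. By (b) and (c), there are faces $x,y$ of $B_\ell+n$, labeled so that $h_0\cdot(y-x)\ge0$, joined by a path of cost at most $h_0\cdot(y-x)-\eta\ell+O(\log\ell)$. Reverse this path, then a path from $o$ to $x$, then a path from $y$ to $o+2n$. By Lemma~\ref{lem:transport}, the total cost is at most $2h_0\cdot n-\eta\ell/2$ for large $\ell$. Hence $T(2n)<2h_0\cdot n\le\tau(2n)$, a contradiction.
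\end{proof}

\subsection{The Wulff shape}

\begin{prop}\label{prop:wulff}
In the ordered regime, $W=\overline\Omega$ and $\mu^+\ne\mu^-$. In the other regimes, $W=\{0\}$.
\end{prop}

\begin{proof}
In the first two steps we suppose that $W\ne\{0\}$. We fix an exposed point $h_0\ne0$ and write $\Cs_\ell$ for the inverse Kasteleyn matrix with the boundary condition of Lemma~\ref{lem:good}.

\step{Step 1: the segment $(-h_0,h_0)$ avoids the amoeba}
Suppose that a zero $\chi_*$ of $P$ lies above this segment. Parametrize a branch of the spectral curve through $\chi_*=\chi(0)$ by $\zeta$ in a small disc. Choose a holomorphic family $F^\zeta\not\equiv0$ of solutions with multiplier $\chi(\zeta)$. Use orthonormal coordinates in which $h_0=(0,|h_0|)$, and write $\log|\chi(\zeta)|=(h_1(\zeta),h_2(\zeta))$. We may assume that $|h_2|\le|h_0|-\delta$ on the disc.

The harmonic function $h_1$ vanishes at $0$, but not identically. Otherwise the branch would be a piece of $\chi_*\exp(\CC h_0)$, and $P$ would have infinitely many zeros on $\TT^2$. So $h_1$ takes both signs.

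For a fixed vertex $u$ we have
\[
F^\zeta_u=\sum_v\Cs_\ell(u,v)\,(K_\D F^\zeta)_v ,
\]
where only vertices with $|v|=\ell+O(1)$ contribute. By \eqref{eq:monomer}, the term of $v=(v_1,v_2)$ is at most $\exp(h_1(\zeta)v_1-\delta|v_2|+o(\ell))$. Let $S_\ell^+$ and $S_\ell^-$ be the sums over $v_1\ge0$ and $v_1<0$.

Where $h_1\le0$, we have $|S_\ell^+|\le e^{o(\ell)}$. Where $h_1\ge0$, this holds for $S^-_\ell$, hence also for $S_\ell^+=F_u^\zeta-S_\ell^-$. Moreover, $S^+_\ell$ is exponentially small on a fixed closed disc where $h_1<0$. By the two-constants theorem, $S^+_\ell\to0$ on the whole parameter disc, and so does $S^-_\ell$. Thus $F^\zeta\equiv0$, a contradiction.

It follows that the regime is not critical, and that $W\subset\overline\Omega$ by convexity.

\step{Step 2: $\mu^+\ne\mu^-$}
Extend $\Cs_\ell(\cdot,v)$ by zero. Its image under $K$ is $\delta_v$ plus a term of size $e^{o(\ell)}$ supported near the boundary. Since $K^{-1}$ decays exponentially, $\Cs_\ell-K^{-1}=O(e^{-c\ell})$ on $B_{\ell/2}$.

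Assume without loss of generality that $h_0\cdot\eb_1\ne0$, and let $\gamma$ join faces $x,y$ within a bounded distance of $\RR\eb_1$. Translate $x$ near the origin and take for $\ell$ a large fixed multiple of $|y-x|$. Then \eqref{eq:stable} and Lemma~\ref{lem:good} give $\mu_0(w_\gamma)\le Ce^{-c|y-x|}$.

Let $\sigma,\sigma'$ be independent with law $\mu_0$, and $q=\sigma\sigma'$. The domain walls of $q$ are disjoint loops and bi-infinite paths of the cubic dual graph. If a path $\gamma'$ from $x$ to $y$ lies in a wall, then $w_{\gamma'}(\sigma)w_{\gamma'}(\sigma')=1$. Flipping both replicas between $\gamma'$ and $\gamma$ does not change $q$, so
\[
\mathbb P(\gamma'\subset\text{walls})=\mathbb E\bigl[w_\gamma(\sigma)w_\gamma(\sigma')\mathbf 1_{\gamma'\subset\text{walls}}\bigr].
\]
At most two simple paths from $x$ to $y$ lie in the walls. Summing over $\gamma'$,
\begin{equation}\label{eq:walls}
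\mathbb P(x\text{ and }y\text{ lie on the same wall})\le2\mu_0(w_\gamma)^2\le Ce^{-c|y-x|}.
\end{equation}

The field $q$ is invariant and has finite energy, so it has at most one infinite cluster of each sign \cite{BK}. Hence there is at most one infinite wall. If $x$ lay on it with probability $p>0$, the Ces\`aro limit of the probability that $x$ and $x+j\eb_1$ both do would be at least $p^2$. This contradicts \eqref{eq:walls}, so all walls are loops.

A loop around a vertex crosses the horizontal line through it on both sides. By \eqref{eq:walls} and the Borel--Cantelli lemma, finitely many loops surround each vertex. So $q$ has exactly one infinite cluster, made of the vertices outside all loops. Its sign is a tail variable of $(\sigma,\sigma')$, and it is uniform by symmetry. Therefore $\mu_0$ is not extremal.

With Proposition~\ref{prop:disordered}, Steps 1 and 2 show that $W\ne\{0\}$ is only possible in the ordered regime.

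\step{Step 3: in the ordered regime, $\Omega\subset W$}
Since $P>0$ on $\TT^2$, there is an expansion
\begin{equation}\label{eq:log}
-\log P(\chi)=\sum_{n\in\ZZ^2}a_n\chi^n,\qquad\log|\chi|\in\Omega,
\end{equation}
with $a_n=a_{-n}$ real. For each $h\in\Omega$ we have $|a_n|\le Ce^{-|h\cdot n|-c|n|}$. By \eqref{eq:torus},
\begin{equation}\label{eq:poisson}
\log|p_\Lambda(\eps)|=-\tfrac12[\ZZ^2:\Lambda]\sum_{n\in\Lambda}\eps(n)a_n .
\end{equation}
Fix $h\in\Omega$ and $n$ with $h\cdot n\ne0$. Let $\Lambda$ be generated by $jn$ and $jn'$, where $n'$ is fixed and far from the line $\RR n$. Then the four numbers $|p_\Lambda(\eps)|$ agree up to a relative error $O(j^2e^{-j|h\cdot n|})$. Since $p_\Lambda(1)<0$, \eqref{eq:sum} shows that three sectors have relative weight $O(j^2e^{-j|h\cdot n|})$.

Sectors are systems without defects, and reversing a closed path along $jn$ changes the sector. Lemma~\ref{lem:transport} then gives $\tau(n)\ge|h\cdot n|$, so $h\in W$. In particular $W\ne\{0\}$, and Steps 1 and 2 apply.
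\end{proof}

\section{Proof of Theorem \ref{thm:main2}}\label{sec:proof}

It remains to show that $\mu^\pm$ are the only extremal measures. The relevant set of frequencies is
\[
\Sigma=\bigl\{\chi/\chi':\ P(\chi)=P(\chi')=0,\ \log|\chi|=\log|\chi'|\in W\bigr\}\subset\TT^2 .
\]
Sections~\ref{sec:rigid} and~\ref{sec:finite} prove that it is finite. Section~\ref{sec:liouville} contains the Liouville theorem.

\subsection{Absence of rigid interfaces}\label{sec:rigid}

\begin{lem}\label{lem:rigid}
In the ordered regime, and in any basis of $\ZZ^2$, the Laurent polynomial $z\mapsto P(z,e^{\tau(\eb_2)})$ is not identically zero.
\end{lem}

\begin{proof}
Otherwise $\hat K(z,e^{\tau(\eb_2)})$ kills a non-zero vector of Laurent polynomials in $z$. Its coefficients define a solution of $Kf=0$ supported in a vertical strip, with $f_{u+\eb_2}=e^{\tau(\eb_2)}f_u$. Three disjoint translates span a space $\mathcal F$ of dimension $3$.

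Let $D$ approximate the rectangle $[-l,l]\times[-L,L]$, where $l$ is fixed so that the three supports stay away from the vertical sides. Take any boundary condition $\xi$, and put $\Theta_\pm=\Theta_D^\xi(o,o\pm L\eb_2)$. Let $X_0$ be a middle band of bounded height on which elements of $\mathcal F$ are determined, and $X_\pm$ bounded bands at the top and bottom. For $f\in\mathcal F$, the function $K_\D f$ is supported on $X_+\cup X_-$, so
\begin{equation}\label{eq:green}
f|_{X_0}=\Cs_+s_++\Cs_-s_-,\qquad\|s_\pm\|\le Ce^{\tau(\eb_2)L}\,\|f|_{X_0}\| .
\end{equation}
Here $\Cs_\pm$ is the block $X_0\times X_\pm$ of $\Cs_D^\xi$, and $s_\pm$ is linear in $f$.

We claim that the $2\times2$ minors of $\Cs_\pm$ are $O(\Theta_\pm^2e^{-2\kappa L})$, for some $\kappa>0$ independent of $L$ and $\xi$. Number the vertices of $\D$ by increasing height. Up to a fixed sign, $\Cs_+(u,v)$ is $(-1)^{u+v}\Pf K_{\D\setminus\{u,v\}}/\Pf K_\D$. A matching contributes to a Pfaffian the product of its entries above the diagonal, times $-1$ for each pair of interlaced edges.

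The product $\Cs_+(u,v)\Cs_+(u',v')$ is thus a sum over pairs of matchings. Suppose that the two use the same edges across some horizontal cut between the bands. Exchanging their parts above the lowest such cut gives a term of $\Cs_+(u,v')\Cs_+(u',v)$ with the same weight and sign. All these terms cancel in the minor.

As in \eqref{eq:monomer}, the remaining pairs inject into pairs of spin configurations with disorder lines, which we choose to coincide between the bands. The two configurations must differ in each of $cL$ separated bands of bounded size. Given all other spins, they agree on one such band with probability at least $c$. This proves the claim for $\Cs_+$, and $\Cs_-$ is treated in the same way.

The second singular value of $\Cs_\pm$ is therefore $O(\Theta_\pm e^{-\kappa L})$. The left side of \eqref{eq:green} has rank $3$ as a function of $f$, so
\[
\Theta_++\Theta_-\ge c\,e^{(\kappa-\tau(\eb_2))L}\qquad\text{for every }\xi .
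\]
By averaging, the same holds in $B_{2L}$. This contradicts Lemma~\ref{lem:good}, applied to an exposed point with $h_0\cdot\eb_2>\tau(\eb_2)-\kappa$.
\end{proof}

\subsection{Zeros above the Wulff shape}\label{sec:finite}

\begin{prop}\label{prop:finite}
The set $\Sigma$ is finite.
\end{prop}

\begin{proof}
If $W=\{0\}$, this is Proposition~\ref{prop:node}. So we are in the ordered regime, $W=\overline\Omega$, and only $h\in\partial\Omega$ matter. For such $h$, let $\mathcal Z_h$ be the non-empty set of $k\in(\RR/2\pi\ZZ)^2$ with $P(e^{h+ik})=0$. Let $d_h(k)$ be the order of vanishing of $t\mapsto P(e^{th+ik})$ at $t=1$. This integer is finite, and it is positive exactly on $\mathcal Z_h$.

\step{Step 1: $d_h$ is positive definite}
The argument is modeled on the classical proof that the zeta function has no zero on the line $\re s=1$. By \eqref{eq:sum} and \eqref{eq:signs}, $p_\Lambda(\eps)>|p_\Lambda(1)|$ for every $\Lambda$ and every $\eps\ne1$. By \eqref{eq:poisson}, the sum of the $a_m$ over $\{m\in\Lambda:\eps(m)=-1\}$ is positive.

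Let $\Lambda$ be generated by $n\ne0$ and $Ln'$, with $\eps(n)=-1$, and let $L\to\infty$. We obtain
\[
b_n:=a_n+a_{3n}+a_{5n}+\cdots\ \ge0 .
\]
Since $h/2\in\Omega$, we have $|b_n-a_n|\le Ce^{-|h\cdot n|-c|n|}$. So replacing $a_n$ by $b_n$ in \eqref{eq:log} at $\chi=e^{th+ik}$ causes a bounded error as $t\uparrow1$, and
\[
d_h(k)=\lim_{t\uparrow1}\frac1{|\log(1-t)|}\sum_{n\ne0}b_ne^{th\cdot n}\cos(k\cdot n).
\]
Thus $d_h$ is positive definite. In particular $P(e^h)=0$, and there are unit vectors $\mathsf v_k$ in a Hilbert space with $\langle\mathsf v_k,\mathsf v_{k'}\rangle=d_h(k-k')/d_h(0)$.

\step{Step 2: every $\mathcal Z_h$ is finite}
Otherwise this proper real algebraic subset of the torus contains an analytic arc. Take points $k^1,\dots,k^M$ on the arc, with $M>d_h(0)^2$. Each $\mathsf v_{k^i}$ has inner product at least $1/d_h(0)$ with $\mathsf v_0$. By Bessel's inequality they are not pairwise orthogonal, so some $k^i-k^j$ with $i\ne j$ lies in $\mathcal Z_h$. This holds for all choices of the points, so by analyticity all differences of two points of the arc lie in $\mathcal Z_h$.

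As $\mathcal Z_h$ has empty interior, the arc is straight. Then $\mathcal Z_h$ contains a whole line through $0$, which cannot be dense and so is rational. In a suitable basis, $P(z,e^{h_2})=0$ for all $z$, with $h_2\ge0$. The horizontal line through $h$ lies in the amoeba, so it supports $W$ and $h_2=\tau(\eb_2)$. This contradicts Lemma~\ref{lem:rigid}.

\step{Step 3: $d_h(0)=1$ if $h$ has a rational direction}
Choose the basis so that $h=(0,h_2)$ with $h_2>0$, and put $r=e^{-h_2}$. Write
\[
P(1,w)=a\prod_i(1-w_iw)(1-w_i/w),\qquad a>0,\quad|w_i|\le r.
\]
The value $r$ occurs $d_h(0)$ times among the $w_i$. Let $\Lambda$ be generated by $\eb_1$ and $L\eb_2$, and let $\eps$ take the values $1$ and $-1$ on them. By \eqref{eq:torus} and \eqref{eq:signs},
\[
p_\Lambda(\eps)+p_\Lambda(1)=a^{L/2}\Bigl(\prod_i(1+w_i^L)-\prod_i(1-w_i^L)\Bigr)=2a^{L/2}\Bigl(\sum_iw_i^L+O(r^{3L})\Bigr).
\]
By \eqref{eq:sum}, this is twice the total weight of the two sectors having a given value of $\alpha(\eb_1)$, namely the lighter of the two such pairs.

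Configurations with a given $\alpha(\eb_1)$ form a one-dimensional model of finite range. Its transfer matrix is primitive and commutes with the spin flip. By the Perron--Frobenius theorem, its periodic and antiperiodic partition functions are both $\lambda^L(1+o(1))$, where $\lambda$ is the top eigenvalue. Recalling the factor $\frac12$ in $Z_\alpha$, we get
\[
\sum_iw_i^L=\tilde\lambda^L(1+o(1))+O(r^{3L})
\]
for some $\tilde\lambda>0$. Necessarily $\tilde\lambda=r$. Dividing by $r^L$ and taking Ces\`aro means gives $d_h(0)=1$.

\step{Conclusion}
Consider the points of the Jordan curve $\partial\Omega$ at which the gradient of $h\mapsto P(e^h)$ vanishes. They form a set which is semialgebraic in $e^h$, and whose complement is dense by Step 3. So this set is finite. At every other point, the curve $\{P(e^h)=0\}$ is smooth and its tangent supports $\Omega$. The radial direction is then transversal, and $d_h(0)=1$.

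When $d_h(0)=1$, we have $k\in\mathcal Z_h$ iff $\mathsf v_k=\mathsf v_0$. So $\mathcal Z_h$ is a subgroup, which is finite by Step 2. Altogether, $\Sigma$ consists of torsion points and finitely many others. It is semialgebraic and countable, hence finite.
\end{proof}

\subsection{A Liouville theorem for the Kasteleyn matrix}\label{sec:liouville}

\begin{prop}\label{prop:liouville}
Let $R$ be an antisymmetric matrix indexed by the vertices of $\GD$, with $KR=0$. Suppose that $|R(u,v)|\le C_\eta e^{\tau(u-v)+\eta|u-v|}$ for every $\eta>0$. Then, for all $u,v$, the function $n\mapsto R(u+n,v+n)$ is a linear combination of the characters $y^n$, $y\in\Sigma$.
\end{prop}

\begin{proof}
Fix $u,v$ and put $\varrho(n,m)=R(u+n+m,v+n)$. After enlarging the constants so that $C_\eta\ge1$, we have $|\varrho(n,m)|\le\mathsf w(m)$, where
\[
\log\mathsf w(m)=\tau(m)+\inf_{\eta>0}\bigl(\eta|m|+\log C_\eta\bigr).
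\]
The infimum is a non-negative, non-decreasing, concave function of $|m|$, and it is $o(|m|)$. So $\mathsf w$ is submultiplicative. The series $\sum c_{n,m}Y^nX^m$ with $\sum|c_{n,m}|\mathsf w(m)<\infty$ form a commutative Banach algebra $\mathcal A$. Its characters are the evaluations at $(y,\chi)$ with $y\in\TT^2$ and $\log|\chi|\in W$.

The array $\varrho$ is a bounded linear form on $\mathcal A$. Multiplying $\hat K$ by its adjugate shows that $P$, acting by translations, kills every solution of $Kf=0$. Applied to each variable of $R$, this shows that $\varrho$ vanishes on the closed ideal $\mathcal I$ generated by $P(X)$ and $P(XY^{-1})$.

The joint spectrum of $Y=(Y_1,Y_2)$ in $\mathcal A/\mathcal I$ lies in the finite set $\Sigma$. Let $\pi_y$ be the corresponding Riesz idempotents. The powers $Y^n$, $n\in\ZZ^2$, are bounded. By Gelfand's theorem \cite{Gelfand}, an element with spectrum $\{1\}$ whose positive and negative powers are bounded is the identity. Hence $Y^n=\sum_{y}y^n\pi_y$ in $\mathcal A/\mathcal I$, and we conclude by applying $\varrho$.
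\end{proof}

\subsection{End of the proof}

Let $\mu$ be an extremal Gibbs measure, and write $\mu=\lim\mu_{B_\ell}^\xi$. By \eqref{eq:monomer} and Lemma~\ref{lem:transport}, the matrices $\Cs_{B_\ell}^\xi$ converge entrywise along a subsequence, and the limit $\Cs$ satisfies the growth bound of Proposition~\ref{prop:liouville}. It is antisymmetric, $K\Cs=1$, and $\mu(\Phi^t)=\Pp_t(\Cs)$ by \eqref{eq:local}.

Apply Proposition~\ref{prop:liouville} to $R=\Cs-K^{-1}$. It follows that $n\mapsto\mu(\Phi_n)-\mu_0(\Phi)$ is a trigonometric polynomial for every even local $\Phi$. By \eqref{eq:density}, its absolute value has mean zero, so it vanishes identically. The symmetrization of $\mu$ is therefore $\mu_0=\frac12(\mu^++\mu^-)$, and uniqueness of the extremal decomposition gives $\mu\in\{\mu^+,\mu^-\}$.

This proves Point 1 of Theorem~\ref{thm:main2}. Point 2 follows from Propositions~\ref{prop:disordered}, \ref{prop:critical} and~\ref{prop:wulff}. Point 3 follows from Corollary~\ref{cor:invariant} and Proposition~\ref{prop:wulff}. Theorem~\ref{thm:main} is contained in Points 2 and 3. \qed

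\end{document}
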